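# A Weyl law for optimal Laplace eigenvalues in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the supremum of the $k$-th normalized Laplace eigenvalue of a closed $n$-manifold, taken over a conformal class or over all mass densities. By results of Korevaar and of Grigor'yan, Netrusov and Yau, both suprema have order $k^{2/n}$. We prove that both obey a Weyl law with a constant depending only on $n$, and that the same holds for a family of problems joining the two. For densities and $n\ge3$, we show that every asymptotically optimal sequence equidistributes. Finally, we prove that the Weyl constant of the density problem equals the classical one up to a factor $1+O(n^{-1}\log n)$.

## 1. Introduction

Maximizing a Laplace eigenvalue over a class of weights is a classical problem of spectral geometry. On a closed manifold of dimension $n\geq3$ it has two natural versions. One may vary the metric in a conformal class, which gives the conformal spectrum of Colbois and El Soufi [1]. One may also fix the metric and vary the mass density. In the second case the maximizers are energy densities of harmonic maps into spheres, as shown by Karpukhin and Stern [6] for the first eigenvalue and by Vinokurov [12] for the higher ones. The two versions are the endpoints of a family of problems related to $p$-harmonic maps [13].

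The order of growth of the optimal eigenvalues is known. Korevaar [7] bounded the $k$-th conformal eigenvalue by $Ck^{2/n}$, and Grigor'yan, Netrusov and Yau [3] obtained the corresponding bound for densities. Hassannezhad [4] showed that the coefficient of $k^{2/n}$ in Korevaar's bound can be taken to depend only on $n$. Lower bounds of the same order come from the classical Weyl law and from attaching $k$ round spheres [1]. On the two-sphere the optimal value is exactly $8\pi k$, by a theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich [5].

For $n\ge3$ the upper and lower constants are far apart, and to our knowledge three questions have remained open:

i) whether the optimal eigenvalues have an asymptotic law;

ii) how the optimal weights are distributed for large $k$;

iii) how much an optimal weight can gain over the uniform one.

The classical Weyl law does not answer them, since the weight changes with $k$ and may oscillate or concentrate at the scale of the wavelength.

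We answer i) for the whole family, and ii) for every member other than the conformal one. For densities we answer iii) to leading order in high dimension. The starting point is to fix the eigenvalue and maximize the mass under a bound on the Morse index of a quadratic form. The main step is a localization estimate whose error does not depend on the weight.

Deducing a Weyl law from additivity over cubes is the strategy of Liokumovich, Marques and Neves [9] for the volume spectrum, and of Mazurowski [11] for the $p$-Laplacian. Our equidistribution theorem is an analogue of that of Marques, Neves and Song [10] for minimal hypersurfaces. The bound on the constant uses the IMS localization formula [2] and plane waves as in Kröger's inequality [8].

## 2. Preliminaries and Notation

Throughout, $2\le p\le n$ and $(M,g)$ is a closed connected Riemannian $n$-manifold. We write $|A|$ for the volume of a set $A$, $\omega_n$ for the volume of the Euclidean unit ball, and
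$$W_n=4\pi^2\omega_n^{-2/n}$$
for the classical Weyl constant. A *weight* is a bounded measurable nonnegative function. It is *admissible* if it is also bounded away from zero. We use the convention $0^0=1$.

For an admissible $h$ and $k\geq0$, let
$$\lambda_k(h)=\min_{\substack{X\subset H^1(M)\\ \dim X=k+1}}\ \max_{u\in X\setminus\{0\}}\frac{\int_M h^{1-2/p}|\nabla u|^2}{\int_M h\,u^2}.$$

**Definition 2.1.** The $k$-th optimal eigenvalue is
$$\Lambda_{k,p}(M,g)=\sup\Big\{\lambda_k(h)\Big(\int_M h\Big)^{2/p}\ :\ h\in C^\infty(M),\ h>0\Big\}.$$

For $p=2$ this is the density problem for $-\Delta u=\lambda hu$. For $p=n$, the numbers $\lambda_k(h)$ are the Laplace eigenvalues of the metric $h^{2/n}g$, so $\Lambda_{k,n}$ is the $k$-th conformal eigenvalue.

We use one nonelementary result. For an annulus $A=\{r\le|x-x_0|<R\}$ with $0\le r<R$, set $2A=\{r/2\le|x-x_0|<2R\}$.

**Theorem 2.2** (from [3, Theorem 1.1]). *There is $\gamma_n>0$ with the following property. For every finite nonatomic Borel measure $\nu$ on $\mathbb R^n$ and every $m\ge1$, there are annuli $A_1,\dots,A_m$ such that $\nu(A_i)\ge\gamma_n\nu(\mathbb R^n)/m$ and the sets $2A_i$ are pairwise disjoint.*

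## 3. An Equivalent Formulation of the Optimization Problem

Let $w$ be a weight on an open subset $U$ of $M$ or of $\mathbb R^n$, and set
$$Q_w(u)=\int_U w^{p-2}\big(|\nabla u|^2-w^2u^2\big).$$
We denote by $N(w;U)$ the supremum of the dimensions of the subspaces of $H^1(U)$ on which $Q_w$ is negative definite. We define $N_0(w;U)$ in the same way with $H^1_0(U)$. On $M$ the two indices coincide.

**Lemma 3.1.**

1. *If $U_1,\dots,U_J\subset U$ are disjoint open sets, then $\sum_jN_0(w;U_j)\le N_0(w;U)$. If they also cover $U$ up to a null set, then $N(w;U)\le\sum_jN(w;U_j)$.*
2. *If $U\subset\mathbb R^n$ and $w_r(x)=r^{-1}w(x/r)$, then $N(w_r;rU)=N(w;U)$ and $\int_{rU}w_r^p=r^{n-p}\int_Uw^p$.*
3. *Suppose two metrics on $U$ satisfy $\tau^{-2}g_0\le g_1\le\tau^2g_0$. Then each index of $\tau^{-n-1}w$ for one metric is at most the same index of $w$ for the other.*

**Proposition 3.2.** *For every $k\ge1$,*
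$$\Lambda_{k,p}(M,g)^{p/2}=\sup\Big\{\int_Mw^p\ :\ w\text{ admissible},\ N(w;M)\le k\Big\}.$$

The constant of the Weyl law is defined by the same problem on the cube. Let
$$a=a(n,p)=\sup\Big\{N(w;I)^{-p/n}\int_Iw^p\ :\ w\text{ admissible on }I=(0,1)^n\Big\}.$$
Here $1\le N(w;I)<\infty$, since $Q_w$ is negative on constants and $H^1(I)$ embeds compactly in $L^2(I)$.

**Lemma 3.3.** *We have $0<a<\infty$. For every Euclidean cube $I$ and every admissible $w$ on $I$,*
$$\int_Iw^p\le a\,N(w;I)^{p/n}|I|^{1-p/n}.\tag{3.1}$$

These three statements are proved in Appendix A.

## 4. Asymptotics of the Optimal Eigenvalues

We state the three main theorems here and prove them in the subsections below. Set $c(n,p)=a(n,p)^{2/p}$.

**Theorem 4.1.** *For every closed connected Riemannian $n$-manifold and every $2\le p\le n$,*
$$\lim_{k\to\infty}\frac{\Lambda_{k,p}(M,g)}{k^{2/n}}=c(n,p)\,|M|^{\frac2p-\frac2n}.$$

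For $p=n$ the limit depends neither on the manifold nor on the conformal class.

**Theorem 4.2.** *Let $p<n$, and let $h_k$ be admissible weights such that*
$$\lambda_k(h_k)\Big(\int_Mh_k\Big)^{2/p}\Big/\Lambda_{k,p}(M,g)\to1 .$$
*Then the probability measures $h_k\,dv_g/\int_Mh_k$ converge weakly to $dv_g/|M|$.*

No genericity assumption on $g$ is needed, and the whole sequence converges. For $p=2$ the proof also applies to bounded densities that vanish somewhere. Thus, when the maximizers are energy densities of smooth harmonic maps into spheres, as in [6, 12], these energy densities equidistribute.

**Theorem 4.3.** *We have $c(n,p)\ge W_n$ for all $n$ and $p$. For $n\ge10$,*
$$c(n,2)\le\frac{\big(547\,(n+2)\big)^{2/(n+2)}}{1-768\cdot2^{-n}}\;W_n .$$
*In particular, $c(n,2)=\big(1+O(n^{-1}\log n)\big)W_n$ as $n\to\infty$.*

In dimension two, Theorem 4.1 and [5] give $c(2,2)=8\pi=2W_2$, so an optimal density doubles the high eigenvalues. Theorem 4.3 shows that this gain disappears as the dimension grows.

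### 4.1. The Euclidean Problem

We first show that (3.1) is asymptotically attained along all indices.

**Lemma 4.4.** *Let $I$ be a cube and $\varepsilon>0$. For all large $k$ there is an admissible $w$ on $I$ such that*
$$N(w;I)\le k,\qquad \int_Iw^p\ge(a-\varepsilon)k^{p/n}|I|^{1-p/n}.$$

*Proof.* By scaling, assume $|I|=1$. Choose an admissible $w_0$ with $\int_Iw_0^p>(a-\varepsilon/2)k_0^{p/n}$, where $k_0=N(w_0;I)$. Let $m=\lfloor(k/k_0)^{1/n}\rfloor$. Divide $I$ into $m^n$ equal cubes and place a rescaled copy of $w_0$ on each. By Lemma 3.1, the resulting weight has index at most $m^nk_0\le k$, and its mass is $m^p\int_Iw_0^p$. Since $m^pk_0^{p/n}/k^{p/n}\to1$, the claim follows. ∎

A *polycube* is the interior of a finite union of closed cubes from one grid.

**Lemma 4.5.** *Let $U$ be a polycube and $\varepsilon>0$. There is $C$ such that every admissible $w$ on $U$ satisfies*
$$\int_Uw^p\le(a+\varepsilon)N(w;U)^{p/n}|U|^{1-p/n}+C.$$

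*Proof.* Suppose that $U$ is made of $j$ grid cubes, each of volume $v$. Choose a cube $I\supset U$ made of $J$ grid cubes. Let $N(w;U)\le k$, and set $m_k=(k/j)^{p/n}v^{1-p/n}$.

Extend $w$ to the other $J-j$ cubes using the weights of Lemma 4.4 with index at most $\lfloor k/j\rfloor$. Each of them has mass at least $(a-o(1))m_k$, where $o(1)\to0$ as $k\to\infty$, independently of $w$. The extended weight has index at most $kJ/j$ on $I$. By (3.1), its mass is at most $Jam_k$. Subtracting, we obtain
$$\int_Uw^p\le(ja+o(1))\,m_k=(a+o(1))\,k^{p/n}|U|^{1-p/n}.$$
This proves the claim when $N(w;U)$ exceeds some $k_1$. In the remaining cases we apply the same bound with $k=k_1$. ∎

The next lemma replaces the Neumann index by the Dirichlet index. The two may differ by an arbitrary amount for a given weight, so we modify the weight before comparing them.

**Lemma 4.6.** *Let $O\subset\mathbb R^n$ be bounded and open, let $K\subset O$ be compact, and let $\varepsilon>0$. There is $C$ such that every weight $w$ on $O$ satisfies*
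$$\int_Kw^p\le(a+\varepsilon)N_0(w;O)^{p/n}|O|^{1-p/n}+C.$$

*Proof.* Choose a polycube $U$ with $K\subset U\subset O$. Choose a nonzero $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$ and $\eta=1$ on $K$. Fix $\delta\in(0,1)$, and set
$$B=(1+\delta^{-1})\frac{p^2}{4}\|\nabla\eta\|_\infty^2,\qquad L=\sqrt{B/\delta},\qquad z=\eta w,\qquad y=\max\{z,L\}.$$

For $u\in H^1(U)$, the function $f=\eta^{p/2}u$ belongs to $H_0^1(O)$. Since $\eta^p\le\eta^{p-2}$,
$$w^{p-2}|\nabla f|^2\le(1+\delta)z^{p-2}|\nabla u|^2+Bz^{p-2}u^2,\qquad w^pf^2=z^pu^2.$$
We also have $z^{p-2}\le y^{p-2}$, $Bz^{p-2}\le\delta y^p$ and $z^p\ge y^p-L^p$. Therefore
$$Q_w(f)\le\int_U\Big((1+\delta)y^{p-2}|\nabla u|^2-(1-\delta)y^pu^2+L^pu^2\Big).\tag{4.1}$$

Let $E\subset H^1(U)$ be the space of functions with zero mean on each cube of a fine subdivision of $U$. By the Poincaré inequality, the subdivision can be chosen so that $L^2\int_U u^2\le\delta\int_U|\nabla u|^2$ on $E$. The codimension $C_0$ of $E$ does not depend on $w$. Since $y\ge L$, every $u\in E$ satisfies
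$$L^p\int_Uu^2\le\delta\int_Uy^{p-2}|\nabla u|^2.$$
With $\theta^2=(1-\delta)/(1+2\delta)$, inequality (4.1) then gives
$$Q_w(\eta^{p/2}u)\le(1+2\delta)\,\theta^{2-p}\,Q_{\theta y}(u)\qquad\text{for all }u\in E.$$

Suppose that $Q_{\theta y}$ is negative definite on a subspace $X$. Then $u\mapsto\eta^{p/2}u$ is injective on $X\cap E$, and $Q_w$ is negative definite on its image. Hence
$$N(\theta y;U)\le N_0(w;O)+C_0.$$
The weight $\theta y$ is admissible and $y\ge w$ on $K$. Lemma 4.5 yields
$$\theta^p\int_Kw^p\le(a+\delta)\big(N_0(w;O)+C_0\big)^{p/n}|O|^{1-p/n}+C.$$
We conclude by taking $\delta$ small and using the subadditivity of $t\mapsto t^{p/n}$. ∎

### 4.2. From Cubes to Closed Manifolds

Call an open subset of $M$ *$\tau$-flat* if it lies in a chart where $\tau^{-2}g_0\le g\le\tau^2g_0$, with $g_0$ the Euclidean metric. On such a set, volumes change by a factor of at most $\tau^n$. By Lemma 3.1(3), Lemmas 4.4 and 4.6 therefore remain true for the metric $g$ on $\tau$-flat sets, provided $\tau$ is close enough to $1$ in terms of $\varepsilon$, $n$ and $p$.

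**Proposition 4.7.** *Let $O\subset M$ be open, let $K\subset O$ be compact, and let $\varepsilon>0$. There is $C$ such that every weight $w$ on $M$ satisfies*
$$\int_Kw^p\le(a+\varepsilon)N_0(w;O)^{p/n}|O|^{1-p/n}+\varepsilon\int_Mw^p+C.$$

*Proof.* Cover $K$ by geodesic balls $B(x_j,r)$, $1\le j\le J$, such that each $B(x_j,2r)$ is $\tau$-flat and contained in $O$. Fix an integer $m>J/\varepsilon$ and set $d=r/m$.

For each $j$ we can choose $s_j\in\{r,r+d,\dots,2r-d\}$ such that the shell
$$S_j=\{x:\ s_j<\operatorname{dist}(x,x_j)<s_j+d\}$$
satisfies $\int_{S_j}w^p\le m^{-1}\int_Mw^p$. Define
$$O_j=B(x_j,s_j+\tfrac d2)\setminus\bigcup_{i<j}\overline B(x_i,s_i+\tfrac d2),\qquad K_j=\overline B(x_j,s_j)\setminus\bigcup_{i<j}B(x_i,s_i+d).$$
The $O_j$ are disjoint open subsets of $O$, and $K_j\subset O_j$ is compact. A point of $K$ outside all the shells belongs to $K_j$, where $j$ is the first index with $\operatorname{dist}(x,x_j)\le s_j$.

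The radii $s_j$ depend on $w$, but they take only finitely many values. Lemma 4.6 therefore applies to the pairs $K_j\subset O_j$ with a constant independent of $w$, and gives
$$\int_Kw^p\le(a+\varepsilon)\sum_jN_0(w;O_j)^{p/n}|O_j|^{1-p/n}+\varepsilon\int_Mw^p+C.$$
Hölder's inequality and Lemma 3.1(1) complete the proof. ∎

*Proof of Theorem 4.1.* Apply Proposition 4.7 with $K=O=M$. By Proposition 3.2,
$$(1-\varepsilon)\Lambda_{k,p}^{p/2}\le(a+\varepsilon)k^{p/n}|M|^{1-p/n}+C.$$
This gives the upper bound for the limit.

For the lower bound, choose finitely many $\tau$-flat coordinate cubes $I_j$ with disjoint closures and total volume $V\ge(1-\varepsilon)|M|$. The set $R=M\setminus\bigcup_j\overline{I_j}$ has Lipschitz boundary, so $C_1=N(1;R)$ is finite. Set $w=1$ on $R$. On $I_j$ use the weight of Lemma 4.4 with index at most
$$k_j=\big\lfloor(k-C_1)|I_j|/V\big\rfloor.$$
Lemma 3.1(1) gives $N(w;M)\le k$. Moreover,
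$$\int_Mw^p\ge(a-\varepsilon)\sum_jk_j^{p/n}|I_j|^{1-p/n}=(a-\varepsilon+o(1))\,k^{p/n}V^{1-p/n}.$$
We apply Proposition 3.2, and let $k\to\infty$ and then $\varepsilon\to0$. ∎

*Proof of Theorem 4.2.* Put $w_k^p=\lambda_k(h_k)^{p/2}h_k$. Then $N(w_k;M)\le k$ and, by Theorem 4.1,
$$\int_Mw_k^p=(a+o(1))\,k^{p/n}|M|^{1-p/n}.$$
Let $\mu$ be a weak limit of $w_k^p\,dv_g/\int_Mw_k^p$ along a subsequence. Let $O_1$ be an open set whose boundary is null for both $\mu$ and $dv_g$. Set $O_2=M\setminus\overline{O_1}$ and $v_i=|O_i|/|M|$.

Along a further subsequence, $N_0(w_k;O_i)/k\to t_i$ with $t_1+t_2\le1$. Apply Proposition 4.7, let $k\to\infty$ and $\varepsilon\to0$, and exhaust $O_i$ by compact sets. We obtain $\mu(O_i)\le t_i^{p/n}v_i^{1-p/n}$. By the arithmetic–geometric mean inequality,
$$1=\mu(O_1)+\mu(O_2)\le\sum_{i=1}^2t_i^{p/n}v_i^{1-p/n}\le\sum_{i=1}^2\Big(\frac pn\,t_i+\Big(1-\frac pn\Big)v_i\Big)\le1.$$
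All these inequalities are thus equalities. Since $p<n$, this forces $t_i=v_i$ and $\mu(O_i)=v_i$. The open sets of this kind are closed under finite intersections and generate the Borel sets. Hence $\mu=dv_g/|M|$. ∎

### 4.3. The Density Problem in High Dimension

A density with few negative directions may still produce very negative eigenvalues, which prevents a direct use of Kröger's argument. We show that discarding an exponentially small fraction of the mass bounds these eigenvalues from below.

*Proof of Theorem 4.3.* Taking $h=1$ in Definition 2.1, the classical Weyl law and Theorem 4.1 give $c(n,p)\ge W_n$.

Now let $p=2$ and $n\geq 10$, so that $c(n,2)=a$. We work on the torus $T=\mathbb R^n/\mathbb Z^n$. By Theorem 4.1 and Proposition 3.2, there are admissible weights $w=w_k$ such that
$$N(w;T)\le k,\qquad\int_Tw^2=(a+o(1))k^{2/n}.$$

Let $m=\lceil8k^{1/n}\rceil$ and $\ell=1/(4m)$. For $z\in\ell\mathbb Z^n/\mathbb Z^n$, let $B_z$ and $B_z^*$ be the open cubes centred at $z$ with sides $2\ell$ and $4\ell$. Set $n_z=N_0(w;B_z^*)$. The cubes $B_z^*$ split into $4^n$ families of disjoint cubes, so
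$$\sum_zn_z\le4^nk.\tag{4.2}$$

*Step 1: the mass of one cube.* Let $\eta$ be a function with values in $[0,1]$ that equals $1$ on $B_z$, vanishes on $\partial B_z^*$, and satisfies $|\nabla\eta|\le1/\ell$. If $u\in H^1(B_z^*)$ has zero mean, then $\|u\|_2\le(4\ell/\pi)\|\nabla u\|_2$. Thus
$$\|\nabla(\eta u)\|_2^2\le(1+4/\pi)^2\|\nabla u\|_2^2\le\tfrac{11}2\|\nabla u\|_2^2.$$
Set $y=\max\{\eta w/\sqrt6,\delta\}$. For $\delta>0$ small enough, every such $u$ satisfies $6\delta^2\|u\|_2^2\le\frac12\|\nabla u\|_2^2$, and hence $Q_w(\eta u)\le6Q_y(u)$. It follows that $N(y;B_z^*)\le n_z+1$. By (3.1),
$$\int_{B_z}w^2\le6a\,(n_z+1)^{2/n}(4\ell)^{n-2}.$$
If $n_z\ge1$, then $(n_z+1)^{2/n}\le2n_z$. Using (4.2) and $16\ell\le k^{-1/n}/2$, we get
$$\sum_{z:\,n_z\ge1}\int_{B_z}w^2\le192\,a\,k\,(16\ell)^{n-2}\le768\cdot2^{-n}a\,k^{2/n}.\tag{4.3}$$

*Step 2: truncation.* Define $\chi_z(x)=\prod_i\cos\big(\pi(x_i-z_i)/(2\ell)\big)$ on $B_z$, and $\chi_z=0$ elsewhere. Then, almost everywhere,
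$$\sum_z\chi_z^2=1,\qquad\sum_z|\nabla\chi_z|^2=b:=\frac{n\pi^2}{4\ell^2}=(256\pi^2n+o(1))\,k^{2/n}.$$
Set $\sigma=w^2\sum_{z:\,n_z=0}\chi_z^2$ and $a'=(1-768\cdot2^{-n})a$. By (4.3),
$$s:=\int_T\sigma\ge(a'+o(1))k^{2/n}.$$
If $n_z=0$, then $Q_w(\chi_zu)\ge0$ for every $u\in H^1(T)$. Summing over these $z$ gives
$$\int_T\sigma u^2\le\sum_z\int_T|\nabla(\chi_zu)|^2=\int_T|\nabla u|^2+b\int_Tu^2.$$
Thus $-\Delta-\sigma\ge-b$. Since $\sigma\le w^2$, this operator has at most $k$ negative eigenvalues. Their sum is therefore at least $-kb$.

*Step 3: plane waves.* The functions $e^{2\pi i\xi\cdot x}$, $\xi\in\mathbb Z^n$, are orthonormal, and the quadratic form of $-\Delta-\sigma$ takes the value $4\pi^2|\xi|^2-s$ on them. The variational principle for sums of eigenvalues gives
$$\sum_{\xi\in\mathbb Z^n}\big(s-4\pi^2|\xi|^2\big)_+\le kb.$$
As $s\to\infty$, the left side is asymptotic to $\frac2{n+2}\,s\,(s/W_n)^{n/2}$. Dividing by $k^{1+2/n}$ and letting $k\to\infty$, we find
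$$\Big(\frac{a'}{W_n}\Big)^{(n+2)/2}\le\frac{128\pi^2n(n+2)}{W_n}.$$
Finally, $W_n=4\pi\,\Gamma(1+n/2)^{2/n}\ge2\pi n/e$. The right side is therefore at most $64\pi e\,(n+2)\le547(n+2)$. ∎

## 5. Conclusions

The optimal eigenvalues of a closed manifold obey a Weyl law, with a constant determined by a problem on the Euclidean cube. Apart from the conformal case, optimal weights equidistribute. For densities in high dimension, the uniform weight is asymptotically optimal up to a factor that tends to one.

We have not determined the exact value of $c(n,p)$ for any $n\ge3$. It would be interesting to know whether $c(n,2)=W_n$ for all large $n$, and whether the upper bound in Theorem 4.3 has a conformal counterpart. Our proof of that bound uses the factor $\ell^{n-2}$ in (4.3), which has no analogue when $p=n$. The construction by round spheres in [1] does not give the conformal constant in general: its constant $n|S^n|^{2/n}$ stays bounded as $n\to\infty$, while $c(n,n)\ge2\pi n/e$.

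## References

[1] B. Colbois and A. El Soufi, *Extremal eigenvalues of the Laplacian in a conformal class of metrics: the "conformal spectrum"*, Ann. Global Anal. Geom. 24 (2003), 337–349.

[2] H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, *Schrödinger Operators*, Springer, 1987.

[3] A. Grigor'yan, Y. Netrusov and S.-T. Yau, *Eigenvalues of elliptic operators and geometric applications*, Surv. Differ. Geom. 9 (2004), 147–217.

[4] A. Hassannezhad, *Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem*, J. Funct. Anal. 261 (2011), 3419–3436.

[5] M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, *An isoperimetric inequality for Laplace eigenvalues on the sphere*, J. Differential Geom. 118 (2021), 313–333.

[6] M. Karpukhin and D. Stern, *Existence of harmonic maps and eigenvalue optimization in higher dimensions*, Invent. Math. 236 (2024), 713–778.

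[7] N. Korevaar, *Upper bounds for eigenvalues of conformal metrics*, J. Differential Geom. 37 (1993), 73–93.

[8] P. Kröger, *Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space*, J. Funct. Anal. 106 (1992), 353–357.

[9] Y. Liokumovich, F. C. Marques and A. Neves, *Weyl law for the volume spectrum*, Ann. of Math. 187 (2018), 933–961.

[10] F. C. Marques, A. Neves and A. Song, *Equidistribution of minimal hypersurfaces for generic metrics*, Invent. Math. 216 (2019), 421–443.

[11] L. Mazurowski, *A Weyl law for the $p$-Laplacian*, preprint, 2019.

[12] D. Vinokurov, *Maximizing higher eigenvalues in dimensions three and higher*, preprint, 2025.

[13] D. Vinokurov, *Eigenvalue optimization in higher dimensions and $p$-harmonic maps*, preprint, 2026.

## Appendix A. Technical results

*Proof of Lemma 3.1.* The first inequality in (1) follows by extending functions by zero. For the second, we may assume that each $N(w;U_j)$ is finite. The $Q_w$-orthogonal complement of a maximal negative subspace of $H^1(U_j)$ has codimension $N(w;U_j)$, and $Q_w\ge0$ on it. Hence $Q_w\ge0$ on a subspace of $H^1(U)$ of codimension at most $\sum_jN(w;U_j)$.

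Statement (2) is a change of variables. For (3), we have
$$Q_w^{g_0}(u)\le\tau^{n+2}\int_Uw^{p-2}\big(|\nabla u|_{g_1}^2-\tau^{-2n-2}w^2u^2\big)\,dv_{g_1}.$$
The right side is a positive multiple of $Q^{g_1}_{\tau^{-n-1}w}(u)$. The hypothesis is symmetric in $g_0$ and $g_1$, so the other inequality follows as well. ∎

*Proof of Proposition 3.2.* For admissible $w$, the index $N(w;M)$ is the number of eigenvalues $\lambda_j(w^p)$, $j\geq0$, that are smaller than $1$. Thus $N(w;M)\le k$ if and only if $\lambda_k(w^p)\ge1$. Since $\lambda_k(th)=t^{-2/p}\lambda_k(h)$, the right side of the proposition is the supremum of $\lambda_k(h)^{p/2}\int_Mh$ over all admissible $h$.

It remains to see that smooth weights give the same supremum. Let $h$ be admissible. Choose smooth $h_j\to h$ almost everywhere, with uniform positive upper and lower bounds. Pass to a subsequence along which $\lambda_k(h_j)$ converges, say to $\lambda$.

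The first $k+1$ eigenfunctions for $h_j$, chosen orthonormal in $L^2(h_j\,dv_g)$, are bounded in $H^1(M)$. Along a further subsequence they converge, weakly in $H^1$ and strongly in $L^2$, to an orthonormal system in $L^2(h\,dv_g)$. For each fixed linear combination $u_j$, with limit $u$, we have
$$h_j^{1/2-1/p}\nabla u_j\rightharpoonup h^{1/2-1/p}\nabla u\quad\text{in }L^2.$$
By lower semicontinuity, the Rayleigh quotient for $h$ is at most $\lambda$ on the span of the limits. Hence $\lambda_k(h)\le\lambda$. Since $\int_Mh_j\to\int_Mh$, the proof is complete. ∎

*Proof of Lemma 3.3.* Clearly $a>0$, and (3.1) follows from the definition by scaling. To prove $a<\infty$, let $w$ be admissible on the unit cube $I$. Set $m=N(w;I)+1$, $\nu=w^p\mathbf 1_I\,dx$ and $S=\nu(I)$.

Take $3m$ annuli from Theorem 2.2. Since their doubles are disjoint, at least $m$ of them satisfy both $\nu(2A_i)\le S/m$ and $|2A_i\cap I|\le1/m$. For each of these, let $f_i$ be the radial piecewise linear function that equals $1$ on $A_i$ and vanishes outside $2A_i$. By scale invariance, $\int_{\mathbb R^n}|\nabla f_i|^n\le C_n$.

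Hölder's inequality gives
$$\int_Iw^{p-2}|\nabla f_i|^2\le C_n^{2/n}\Big(\frac Sm\Big)^{1-2/p}m^{2/n-2/p},\qquad\text{while}\qquad\int_Iw^pf_i^2\ge\frac{\gamma_nS}{3m}.$$
These $m$ functions vanish outside pairwise disjoint sets, and $m>N(w;I)$. Therefore $Q_w(f_i)\ge0$ for some $i$. Comparing the two estimates gives $S\le Cm^{p/n}$ with $C=C(n,p)$. Since $m\le2N(w;I)$, we conclude that $a<\infty$. ∎
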